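\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=22mm,vmargin=28mm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\vol{\mathrm{vol}}
\newcommand\GL{\mathrm{GL}}
\newcommand\U{\mathrm{U}}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\g{\mathfrak{g}}
\renewcommand\k{\mathfrak{k}}
\newcommand\p{\mathfrak{p}}
\newcommand\q{\mathfrak{q}}
\renewcommand\AA{\mathcal{A}}
\newcommand\FF{\mathcal{F}}
\newcommand\II{\mathcal{I}}
\newcommand\NN{\mathcal{N}}
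\newcommand\PP{\mathcal{P}}
\newcommand\RR{\mathcal{R}}
\newcommand\PI{\boldsymbol{\pi}}
\newcommand\1{\mathbf{1}}

\title{Theta lifting and period relations for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Petersson norms of $\Qbar$-rational coherent cohomology classes on unitary Shimura varieties attached to Hermitian spaces that are definite at some real place.
For representations of regular weight with generic base change, we prove the period relations predicted by the Tate conjecture, up to algebraic numbers, for all such spaces and all discrete series representations.
This extends results of Harris, Lin, and Grobner--Harris--Lin on holomorphic forms and ball quotients.
The main step is a rationality theorem, in higher coherent cohomology, for the theta kernel of two indefinite unitary groups.
\end{abstract}

\maketitle

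\section{Introduction}

Shimura \cite{sh83} conjectured that, given a Hilbert modular eigenform over a totally real field $F$, the Petersson norms of its arithmetically normalized transfers to quaternion algebras are monomials in $[F:\Q]$ invariants.
Harris \cite{ha93} proved this under a local hypothesis by means of theta lifting, and Yoshida \cite{yo} improved the result.
Relations of this kind are predicted by the Tate conjecture, and they connect automorphic formulas for critical $L$-values with Deligne's conjecture.
Their extension to unitary groups of higher rank has been a basic problem since the work of Harris \cite{ha97} (see also \cite{ha13}).

To describe the problem, let $E$ be a totally imaginary quadratic extension of $F$.
Let $\Pi$ be a conjugate-selfdual cohomological representation of $\GL_n(\A_E)$ which is an isobaric sum of unitary cuspidal representations, with infinitesimal character $\lambda_{v,1}>\dots>\lambda_{v,n}$ at each real place $v$ of $F$.
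Let $V$ be an $n$-dimensional Hermitian space over $E$ of signature $(p_v,q_v)$ at $v$.
Let $\pi$ be an automorphic representation of $\U(V)$ with base change $\Pi$, such that $\pi_v$ is the discrete series representation with Harish-Chandra parameter
\[
 \big((\lambda_{v,j})_{j\in J_v};(\lambda_{v,j})_{j\notin J_v}\big),\qquad J_v\subset\{1,\dots,n\},\quad \#J_v=p_v.
\]
Then $\pi$ contributes to the coherent cohomology of a Shimura variety, which is defined over $\Qbar$.
One expects that the corresponding motive is a twist of $\bigotimes_v\bigwedge^{p_v}M_v$, where the $M_v$ are the conjugates of one motive of rank $n$, and that $J=(J_v)$ labels a Hodge component.
The Petersson norm of a $\Qbar$-rational class should therefore be a product over the elements of $J$.
Our purpose is to prove this (see Theorem \ref{t:period} for a more precise statement).

\begin{thm}
\label{t:intro}
Assume that $\lambda_{v,j}-\lambda_{v,j+1}\ge2$ for all $v,j$.
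Then there are positive real numbers $Q_{v,j}(\Pi)$ with the following property.
For any $V$ which is negative definite at some real place and any $\pi$ as above, the Petersson product of two $\Qbar$-rational classes in the $\pi$-isotypic coherent cohomology belongs to
\[
 \Qbar\cdot\prod_v\prod_{j\in J_v}Q_{v,j}(\Pi).
\]
\end{thm}

The assumption says that the highest weight is regular, and it is needed only when exactly one of $j,j+1$ belongs to $J_v$.
The factors are computed in terms of CM periods and values $L(1,\Pi\times\chi)$.
The theorem shows that the norm does not depend on the finite components of $V$ and $\pi$.
It also expresses the norm as a product of norms on ball quotients, whenever $\Pi$ descends to these.

Earlier results concern holomorphic forms and some families close to them.
Harris \cite{ha99} proved the rationality of theta lifts of holomorphic forms and derived period relations over imaginary quadratic fields.
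Lin \cite{lin} factored the norms of holomorphic forms over the real places.
Grobner--Harris--Lin \cite{ghl} expressed them in terms of norms on ball quotients, assuming that the gaps in the highest weight are at least $n+4$ and that certain archimedean integrals are rational; for the latter hypothesis, see Januszewski \cite{ja}.
The introduction of \cite{ghl} leaves the case of higher cohomology in mixed signature as a prediction of the Tate conjecture, and this is the case treated here.
The papers \cite{lin,ghl} keep track of fields of rationality and allow noncompact Shimura varieties, and we do neither.
Nor do we treat the remaining nonregular weights, for which our method would need the nonvanishing of central $L$-values.
We do not use the endoscopic classification.

Let us outline the proof.
Attach the sign $+$ to $\lambda_{v,j}$ if $j\in J_v$ and the sign $-$ otherwise.
The explicit description of real theta lifts due to Li \cite{li} and Ichino \cite{ich} shows that a suitable lift to a unitary group in $n+1$ variables removes the lowest change of sign.
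After finitely many lifts we reach a totally definite space, where Petersson products are algebraic.
At each step, the Rallis inner product formula compares the norms through a nonzero $L$-value at $s=1$.
So we have to show that each lift preserves rationality up to a known constant.
In general both representations lie in higher cohomology, where rationality cannot be tested by Fourier coefficients or by values at CM points.

We write down a $\bar\partial$-closed form of degree $pr$ with values in the Weil representation of $\U(p,q)\times\U(r,s)$, which generalizes forms of Anderson \cite{an} and Kudla--Millson \cite{km} (see also \cite{bmm}).
Its theta series, normalized by an explicit CM period, define coherent cohomology classes on the product of two Shimura varieties.
We call them theta classes.
The key result is the following (see Theorem \ref{t:theta}).

\begin{thm}
\label{t:intro2}
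Let $V$ and $W$ be Hermitian spaces of any dimensions which are definite of opposite signs at some real place.
Let $\tau$ be an automorphic representation of $\U(W)$ of the kind considered in Theorem \ref{t:intro}.
Then the $\tau$-component of every theta class for $(V,W)$ is $\Qbar$-rational.
\end{thm}

We first treat the case $\dim W=1$, by Serre duality and Shimura's theorem on Hecke $L$-values.
Next we treat the theta lifts of characters of $\U(W)$, which become sums of products of classes of the first kind after a cup product with invariant forms.
Finally we restrict such a lift from $\U(V\oplus Y)$ to $\U(V)\times\U(Y)$ for an auxiliary space $Y$.
This shows that the rationality of the $\tau$-component for one suitable $V$ implies it for every $V$, so that rationality propagates backwards along the chain of lifts.
The idea of restricting a nontempered class to a product of Shimura varieties comes from the work of Ichino--Prasanna \cite{ip} on Hodge classes.

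\subsection*{Notation}

Let $d=[F:\Q]$, let $\A$ be the ad\`ele ring of $F$, and fix a CM type $\Sigma$ of $E$, identified with the set of real places of $F$.
We write $\PI=3.14\ldots$, and $x\sim y$ if $x/y\in\Qbar^\times$.
From now on, \emph{rational} means defined over $\Qbar\subset\C$, except in the phrase ``rational function''.
Operations and inequalities in $\Q^\Sigma$ are taken coordinatewise, and a number stands for a constant vector.
A character of \emph{parity} $N$ and \emph{weight} $c$ is a Hecke character $\chi$ of $E$ with $\chi|_{\A^\times}=\omega_{E/F}^N$ and $\chi_v(z)=(z/|z|)^{2c_v}$ for $v\in\Sigma$.
Such characters exist for every $c\in(\Z+\frac N2)^\Sigma$, with prescribed components at finitely many inert places \cite[\S8.4]{ich}.
For an $L$-function of degree $n$ over $E$, we put $L^*(s)=\PI^{-dns}L^S(s)$, where $S$ is a large finite set of places.
Every Hermitian space $V$ is assumed to be definite at some real place.
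Thus $[\U(V)]=\U(V)(F)\backslash\U(V)(\A)$ is compact, and we give it volume one.

\section{Coherent cohomology}

In this section, we collect the facts about periods and coherent cohomology that we will use.

\subsection{CM periods}

Let $p_E$ be Shimura's period symbol \cite[\S32]{sh98}.
It is a bilinear map on formal sums of embeddings of $E$ with values in $\C^\times/\Qbar^\times$, and it is inverted when one argument is conjugated.
If an abelian variety over $\Qbar$ has CM type $\Phi$ and $v\in\Phi$, then the nonzero periods of a rational holomorphic $1$-form with eigencharacter $v$ are $\sim\PI p_E(v,\Phi)$.
We represent the values of $p_E$ by positive numbers.
For $k,l\in\Q^\Sigma$, put
\[
 \Omega(k,l)=\prod_{v\in\Sigma}\PI^{k_vl_v/2}\prod_{v,w\in\Sigma}p_E(v,w)^{k_vl_w}.
\]
If $\chi$ has weight $\kappa$, and $s\equiv\kappa\bmod\Z$ satisfies $1\le s\le|\kappa|$, then Shimura's theorem \cite{sh75}, \cite[\S32]{sh98} says that
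\begin{equation}
\label{eq:damerell}
 L^*(s,\chi)\sim\Omega(\kappa,2\sgn\kappa).
\end{equation}

\subsection{Rational structures}

Let $V$ be a Hermitian space with an orthogonal basis.
The basis determines decompositions $V_v=V_v^+\oplus V_v^-$ into positive and negative parts, a maximal compact subgroup $K=K_V$, a diagonal torus, and
\[
 \g=\k\oplus\p^+\oplus\p^-,\qquad \p^+=\p_V^+=\bigoplus_v\Hom(V_v^-,V_v^+).
\]
Put $p_V=(\dim V_v^+)_v$.
Let $\AA(V)$ be the space of smooth $K$-finite functions on $[\U(V)]$, and let
\[
 H(V)=H^*(\p^-,\AA(V))
\]
be the cohomology of the complex $\bigwedge\p^+\otimes\AA(V)$.
For a representation $\sigma$ of $K$, the space $\Hom_K(\sigma,H(V))$ is the cohomology of an automorphic vector bundle \cite{ha90}.
Here we take the Shimura datum for which $z\in\C^\times$ acts by $z/\bar z$ on $V_v^+$ and trivially on $V_v^-$.

The connected components of the Shimura variety carry a universal abelian scheme $A$ over $\Qbar$ with an action of $E$, such that the $v$-component of $\operatorname{Lie}A$ is $V_v^+$.
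If $A_0/\Qbar$ has CM type $\bar\Sigma$, then $\Hom_E(H_1^{\mathrm{dR}}(A_0),H_1^{\mathrm{dR}}(A))$ is the filtered flat bundle with fiber $V$.
All automorphic vector bundles are built from its graded pieces.
This gives the canonical rational structure on $H(V)$, which has the following standard properties \cite{ha86,ha90}.

\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item\label{R1}
Cup products, the actions of $K(\Qbar)$ and $\U(V)(\A_f)$, and the restriction maps $H(V_1\oplus V_2)\to H(V_1)\otimes H(V_2)$ are rational.
\item\label{R2}
If $\dim V=1$, then a function of weight $k$ is rational if and only if its values on $\U(V)(\A_f)$ lie in $\Omega(k,2p_V)\Qbar$.
\item\label{R3}
An element of $H^0(V)$ is rational if all its translates under $K(\Qbar)\times\U(V)(\A_f)$ have rational restrictions to the diagonal torus.
\item\label{R4}
The class of $\xi\otimes1$ is rational for every rational $\xi\in\bigwedge\p^+$.
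\item\label{R5}
Let $\vol$ be a rational generator of $\bigwedge^{\mathrm{top}}\p^+$.
The functional $\tr_V(\vol\otimes f)=\int f$, extended by zero to the other degrees, is rational.
\item\label{R6}
Let $V=V_1\oplus V_2$.
Suppose that $\sum_\nu F_\nu\otimes S_\nu$ is a rational element of the generalized Verma module $U(\g)\otimes_{U(\k\oplus\p^-)}\sigma=\Sym(\p^+)\otimes\sigma$ which is killed by $\p_{V_1}^-\oplus\p_{V_2}^-$.
If $z:\sigma\to\bigwedge\p^+\otimes\AA(V)$ is a $K$-equivariant cocycle with rational class, then the restriction of $\sum_\nu(1\otimes F_\nu)z(S_\nu)$ to $\U(V_1)\times\U(V_2)$ is a cocycle with rational class.
\end{enumerate}

Let us indicate how the normalizations arise.
In \ref{R2}, functions of weight one at $v$ are sections of $H^1_{\mathrm{dR}}(A)_v\otimes H^1_{\mathrm{dR}}(A_0)_v^{-1}$, and these two lines have periods $\PI^{1/2}\Omega(v,2p_V-1)$ and $\PI^{1/2}\Omega(v,-1)$.
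Property \ref{R3} is the Zariski density of a Hecke orbit.
In \ref{R4}, the invariant $1$-forms represent the extension classes of the Hodge filtration.
The functional in \ref{R5} is a multiple of the trace map of Serre duality, and \ref{R4} shows that the multiple is algebraic.
The operator in \ref{R6} is a jet map followed by a rational homomorphism of automorphic vector bundles.

\subsection{Representations with coherent cohomology}

Let $\sigma$ be an irreducible representation of $\U(p)\times\U(q)$ with highest weight $s$, and put $\Lambda(\sigma)=s+\rho_c-\rho(\p^+)$.
If the entries of $\Lambda(\sigma)$ are distinct, we arrange them in decreasing order and attach the sign $+$ to those belonging to $\U(p)$ and $-$ to the others.
We call this the \emph{signed sequence} of $\sigma$.
A discrete series representation has a signed sequence in the same way, given by its Harish-Chandra parameter.
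A \emph{string} is a sequence that decreases in steps of one.

\begin{lem}
\label{l:coh}
Let $X$ be an irreducible unitary representation of $\U(p,q)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item
If $X$ has infinitesimal character $\Lambda(\sigma)$, then the differential vanishes on the isotypic component $(\bigwedge\p^+\otimes X)[\sigma]$.
Otherwise this complex is acyclic.
\item
Suppose that $\Lambda(\sigma)$ is regular.
Then $\sigma$ occurs in $H^*(\p^-,X)$ if and only if $X$ is the module $A_\q(\lambda)$ attached to a partition of the signed sequence of $\sigma$ into consecutive strings, with Levi factor given by the signatures of the strings.
In that case $\sigma$ occurs once, in degree
\[
 \#\{\text{$-$ before $+$ in different strings}\}+\#\{\text{$+$ before $-$ in the same string}\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), see \cite{co,oo}.
For (ii), combine \cite{sr} with \cite[Theorem 5.1]{hkp}.
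There $\sigma$ is found in the tensor product of $\bigwedge\p^+$ with the lowest $K$-type, so the degree can be read off from the center of $K$.
\end{proof}

In particular, the cohomology of a discrete series representation $\pi$ is the $K$-type $\sigma_\pi$ with the same signed sequence.
We call $\pi$ \emph{separated} if adjacent entries of opposite signs differ by at least $2$.
Then every string has constant sign, so $\pi$ is the only irreducible unitary representation whose cohomology contains $\sigma_\pi$.

For an irreducible automorphic representation $\pi$ of $\U(V)$, put $H(\pi)=H^*(\p^-,\AA(V)[\pi])$.
Then $H(V)=\bigoplus_\pi H(\pi)$.
Suppose that $\pi_\infty$ is separated.
Then $H(\pi)$ is the $\sigma_\pi\boxtimes\pi_f$-isotypic part of $H(V)$, so it is a rational subspace.
At any fixed level, the projection onto $H(\pi)$ is given by the projection to $\sigma_\pi$ and a rational Hecke operator.
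The cup product and $\tr_V$ give a perfect rational pairing of $H(\pi)$ with $H(\bar\pi)$.
By Lemma \ref{l:coh}(i), $H(\pi)$ is a space of cochains, so it carries the Petersson product $\langle\cdot,\cdot\rangle$; we take monomials in the matrix units to be orthonormal in $\bigwedge\p^+$.
We say that $\pi$ \emph{has period} $Q(\pi)>0$ if the product of any two rational classes in $H(\pi)$ lies in $Q(\pi)\Qbar$.

\section{Theta classes}

In this section, we define the classes that appear in Theorem \ref{t:intro2}.

\subsection{Weil representations}

Let $V$ and $W$ be Hermitian spaces of dimensions $n$ and $m$.
Let $\chi_V,\chi_W$ be characters of parities $n,m$ and weights $c_V,c_W$.
After scaling the form on $W$ by an element of trace zero and fixing an additive character, we obtain the Weil representation $\omega=\FF\otimes\omega_f$ of $\U(V)(\A)\times\U(W)(\A)$ and the theta map $\phi\mapsto\theta(\phi)$; see \cite{hks}, \cite[\S\S2, 8.2]{ich}.
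Here $\FF=\bigotimes_v\FF_v$ is the Fock model.
The construction is symmetric in $V$ and $W$, and Howe duality holds at every place \cite{howe,gt,mi}.

In a Schr\"odinger model attached to a polarization over $F$, the rational vectors are spanned over $\Qbar$ by the functions $P(\sqrt{\PI}x)\exp(\PI\sqrt{-1}\,{}^txZx)\otimes\varphi$, where the coefficients of the polynomial $P$ and of the matrix $Z$, and the values of $\varphi$, are algebraic.
This notion does not depend on the polarization.
It is preserved by the finite adelic groups, by the rational Lie algebras, and by real points with algebraic entries.
Rational vectors have algebraic inner products.

Fix a real place, at which $V$ and $W$ have signatures $(a,a')$ and $(b,b')$.
Let the indices $i,j,l,k$ run over the bases of $V^+,V^-,W^+,W^-$, respectively.
We choose the signs of the data above so that $\FF_v=\C[x,y,u,t]$, where
\[
 x_{ik}\in V^+\otimes W^-,\quad y_{jl}\in V^-\otimes W^+,\quad u_{il}\in(V^+\otimes W^+)^*,\quad t_{jk}\in(V^-\otimes W^-)^*.
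\]
This is the convention of \cite[\S7]{ich} with the signature of one space reversed.
The group $K_V\times K_W$ acts by the natural action twisted by powers of determinants, with exponents
\[
 c_W\pm\tfrac12(b'-b)\ \text{ on }V^\pm,\qquad c_V\pm\tfrac12(a'-a)\ \text{ on }W^\pm.
\]
The spaces $\p_V^+$, $\p_V^-$, $\p_W^-$ are spanned, respectively, by
\begin{gather*}
 E_{ij}=\sum_kx_{ik}t_{jk}-\sum_l\partial_{u_{il}}\partial_{y_{jl}},\\
 E_{ji}=\sum_ly_{jl}u_{il}-\sum_k\partial_{x_{ik}}\partial_{t_{jk}},\qquad
 E_{kl}=\sum_ix_{ik}u_{il}-\sum_j\partial_{y_{jl}}\partial_{t_{jk}}.
\end{gather*}
We say that $\phi\in\FF$ has \emph{central weight} $\kappa$ if the center of $\U(V)$ acts on it with weight $\kappa+nc_W$.

\begin{lem}
\label{l:lines}
Let $n=m=1$, and let $\phi\in\FF$ be a monomial of central weight $\kappa$, so that $\sgn\kappa=-(2p_V-1)(2p_W-1)$.
For rational $\varphi\in\omega_f$, the values of $\theta(\phi\otimes\varphi)$ at finite adelic points lie in $\PI^{-d/4}\Omega(\kappa,\sgn\kappa)\Qbar$.
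\end{lem}

\begin{proof}
The torus $\U(V)\subset\mathrm{SL}_2$ fixes a CM point, whose type $\Phi$ is $\sgn\kappa$ or its conjugate.
Let $|\kappa_v|-\frac12=2r_v+e_v$ be the degree of $\phi_v$, where $e_v\in\{0,1\}$.
Up to an algebraic factor, the value in question is $\prod_v\PI^{r_v+e_v/2}$ times the value at this point of $\delta^r\vartheta$.
Here $\vartheta$ is a Hilbert theta series of weight $\frac12+e$ with algebraic Fourier coefficients, and $\delta^r$ is the Maass--Shimura operator, which includes a factor $(2\PI\sqrt{-1})^{-1}$ for each derivative.
By \cite[\S14]{sh00}, the latter value lies in $p_E(\kappa,\sgn\kappa)\Qbar$.
\end{proof}

\subsection{A cocycle}

Let $\xi_{ij}\in\p_V^+$ and $\zeta_{lk}\in\p_W^+$ be the matrix units, regarded as generators of the exterior algebra.
Put
\[
 \eta_{il}=\sum_j\xi_{ij}y_{jl}+\sum_k\zeta_{lk}x_{ik},\qquad C=\bigwedge_{i,l}\eta_{il}.
\]
Then $C$ has degree $ab$, and under the natural action it transforms by $\det(V^+)^b\det(W^+)^a$.
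Let $\RR_v\subset\C[x,y,t]$ be the space of polynomials killed by all the operators
\begin{equation}
\label{eq:harmonic}
 \sum_k\partial_{x_{ik}}\partial_{t_{jk}},\qquad\sum_j\partial_{y_{jl}}\partial_{t_{jk}}.
\end{equation}
These are the joint harmonics that do not involve $u$.

\begin{lem}
For $R\in\RR_v$, the cochain $CR$ is a cocycle for $\p_V^-\oplus\p_W^-$.
\end{lem}

\begin{proof}
The differential is
\[
 \sum_{i,l}u_{il}\eta_{il}-\sum_{j,k}\partial_{t_{jk}}D_{jk},\qquad D_{jk}=\sum_i\xi_{ij}\partial_{x_{ik}}+\sum_l\zeta_{lk}\partial_{y_{jl}}.
\]
The first sum kills $CR$, since $\eta_{il}C=0$.
The odd derivation $D_{jk}$ sends $\eta_{il}$ to $\xi_{ij}\zeta_{lk}+\zeta_{lk}\xi_{ij}=0$.
Hence the second sum commutes with $C$ up to sign, and it kills $R$ by \eqref{eq:harmonic}.
\end{proof}

\subsection{Theta classes}

Now let $C$ be the product of these forms over the real places.
Let $R\in\bigotimes_v\RR_v$ and $\varphi\in\omega_f$ be rational, and suppose that the coefficients of $CR$ have central weight $\kappa$.
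The associated \emph{theta class} is
\[
 \Theta(R,\varphi)=\NN\cdot[\theta(CR\otimes\varphi)]\in H(V)\otimes H(W),\qquad
 \NN=\PI^{dmn/4}\,\Omega(\kappa,1)\,\Omega(c_W,2p_V)\,\Omega(c_V,2p_W).
\]
The following properties are immediate.
\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item\label{T1}
If $V=V_1\oplus V_2$ and $\chi_V=\chi_{V_1}\chi_{V_2}$, then the Weil representation restricts to a tensor product, $C$ restricts to $\pm C_1C_2$, and $\NN=\NN_1\NN_2$.
The same holds for decompositions of $W$.
\item\label{T2}
A change of $\chi_V$ multiplies theta classes by $\Omega(k,2p_W)\,\nu\circ\det$, where $\nu$ is an automorphic character of $\U(1)$ of weight $k$.
This is a rational unit in $H^0(W)$, by \ref{R2} and \ref{R3}.
The same holds for $\chi_W$.
\item\label{T3}
A change of orthogonal bases amounts to right translation by real points with algebraic entries, so it does not affect the rationality of theta classes.
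\end{enumerate}

\begin{lem}
\label{l:holom}
If $p_Vp_W=0$, then all theta classes are rational.
\end{lem}

\begin{proof}
The classes have degree zero.
By \ref{R3} and \ref{T1}, we may assume that $n=m=1$.
Then $1+\sgn\kappa=2p_V+2p_W$.
By Lemma \ref{l:lines}, the values of the class lie in $\Omega(\kappa+c_W,2p_V)\Omega(\kappa+c_V,2p_W)\Qbar$, as required by \ref{R2}.
\end{proof}

\section{Statement of the main theorems}

In this section, we state the precise forms of Theorems \ref{t:intro} and \ref{t:intro2}.

\subsection{Setup}

Let $\Pi$ be an isobaric sum of unitary cuspidal representations over $E$, of total rank $n$.
We say that an irreducible automorphic representation $\pi$ of $\U(V)$ is \emph{of type} $(\Pi,\lambda,J)$ if
\begin{itemize}[leftmargin=*]
\item $\Pi$ is the base change of $\pi$ at almost all places;
\item for $v\in\Sigma$, $\pi_v$ is a separated discrete series representation with entries $\lambda_{v,1}>\dots>\lambda_{v,n}$, where $\lambda_{v,j}$ has sign $+$ if and only if $j\in J_v$.
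\end{itemize}
We call $\pi$ \emph{eligible} if it is of some such type.

Let $\II$ be the set of pairs $(v,i)$ with $v\in\Sigma$ and $0\le i\le n$, such that $i\in\{0,n\}$ or $\lambda_{v,i}-\lambda_{v,i+1}\ge2$.
Fix an order on $\Sigma$, and order $\II$ first by $v$ and then by decreasing $i$.
An \emph{auxiliary system} for $\pi$ is a family $(\chi_{v,i})_{(v,i)\in\II}$ of characters of parity $n+1$ whose weights $c(v,i)$ and ramification satisfy the following conditions.
\begin{itemize}[leftmargin=*]
\item If $i<n$, then $\lambda_{v,i}>c(v,i)_v>\lambda_{v,i+1}$, where $\lambda_{v,0}=\infty$.
\item If $w\ne v$ or $i=n$, then $c(v,i)_w$ is less than $\lambda_{w,n}$ and less than $c(v',i')_w$ for all $(v',i')$ preceding $(v,i)$.
\item There are distinct inert places $w_{v,i}\nmid2$ at which $V,\pi,\Pi$ are unramified, such that $\chi_{v,i}$ is ramified at $w_{v,i}$ and unramified at the others.
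\end{itemize}
Any finite set of representations with the same $\Pi$ and $\lambda$ has a common auxiliary system.
For a character $\chi=\chi_{v,i}$ of weight $c$, put
\[
 P(\chi)=L^*(1,\Pi\times\chi^{-1})\,\Omega\Big(\sum_j\lambda_j-nc,2\Big)\,\Omega(c,4I),\qquad I_w=\#\{j\mid\lambda_{w,j}>c_w\},
\]
where $\lambda_j=(\lambda_{w,j})_w$.
Since $\chi$ is not a summand of $\Pi$, this is finite and nonzero by \cite{js}.
Finally, put
\[
 e_{v,i}=\1_{J_v}(i)-\1_{J_v}(i+1)\qquad(0\le i\le n).
\]
Since $\pi_v$ is separated, we have $e_{v,i}=0$ unless $(v,i)\in\II$.

\subsection{Period relations and rationality}

\begin{thm}
\label{t:period}
Assume that $V$ is negative definite at some real place.
Let $\pi$ be of type $(\Pi,\lambda,J)$, and let $(\chi_{v,i})$ be an auxiliary system for $\pi$.
Then $\pi$ has a period, and
\[
 Q(\pi)\sim\prod_{(v,i)\in\II}P(\chi_{v,i})^{e_{v,i}}.
\]
\end{thm}

For regular weights, the right-hand side is $\prod_v\prod_{j\in J_v}P(\chi_{v,j})/P(\chi_{v,j-1})$.
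To deduce Theorem \ref{t:intro}, note that $\R_{>0}/{\sim}$ is a vector space over $\Q$.
Using common auxiliary systems, we see that the assignment $\1_J\mapsto Q(\pi)$ respects every linear relation among the vectors $\1_J$ that occur.
Hence it extends to a linear map, whose values on the standard basis are the $Q_{v,j}(\Pi)$.

Fix a real place $v_0$ at which $W$ is definite.
We call $V$ a \emph{partner} of $W$ if it is definite of the opposite sign at $v_0$.
For a theta class $\Theta$, let $\Theta_\tau$ be its component in $H(V)\otimes H(\tau)$.

\begin{thm}
\label{t:theta}
Let $\tau$ be an eligible representation of $\U(W)$.
Then $\Theta_\tau$ is rational for every partner $V$, all $\chi_V,\chi_W$, and every theta class $\Theta$.
\end{thm}

\section{Algebraicity of integrals of matrix coefficients}

In this section, we put the Rallis inner product formula into the form that we need.
Put $s_0=\frac12(m-n)$.

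\subsection{The real case}

Let $G=\U(a,a')$.
We give $G$ the product of the probability measure on $K$ and the top power of a Chern form on $G/K$.
By Hirzebruch proportionality, the Haar measure of covolume one on $\U(V)(\A)$ is a product of such measures and a measure on $\U(V)(\A_f)$ for which open compact subgroups have volume in $\Q$.
For $g=k\exp X$, put $\Delta(g)=\prod_i\cosh(t_i)^{-2}$, where the $t_i$ are the singular values of the off-diagonal block of $X$.
A discrete series representation of $G$ has a rational model with a rational inner product.

\begin{prop}
\label{p:zeta}
Let $\pi$ be a discrete series representation of $G$.
For rational $\phi_1,\phi_2\in\FF_v$ and $f_1,f_2\in\pi$, the integral
\[
 Z(s)=\int_G\Delta(g)^{s-s_0}(\omega(g)\phi_1,\phi_2)\overline{(\pi(g)f_1,f_2)}\,dg
\]
converges for $\operatorname{Re}s>-\frac12$ and belongs to $\Qbar(s)$.
\end{prop}

\begin{proof}
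We may assume that $G$ is noncompact.
The integral is the doubling zeta integral $Z(s,\Phi)$ of a standard $K$-finite section $\Phi$ of a degenerate principal series of $\U(n,n)$.
For any such section, the integrand is $O(\Delta^{\operatorname{Re}s+n/2}\,\Xi)$, where $\Xi$ is Harish-Chandra's function.
So $Z(s,\Phi)$ converges for $\operatorname{Re}s>-\frac12$ and is bounded for $\operatorname{Re}s\ge-\frac14$.

We claim that $Z(s,\Phi)$ is a rational function.
We may assume that it is nonzero and that $\Phi$ lies in one $K$-type of $\U(n,n)$.
These $K$-types have multiplicity one, and the ratio of the eigenvalues of the standard intertwining operator on any two of them is a rational function \cite{lee}.
By the local functional equation \cite{lr}, the ratio $Z(-s,\Phi)/Z(s,\Phi)$ is therefore the product of a rational function, the factor $\gamma(s+\frac12,\pi\times\chi_W^{-1})$, and a function independent of $\pi$ and $\Phi$.
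Up to a constant, the $\gamma$-factor is a product of $n$ ratios $\Gamma_\C(\frac12-s+k)/\Gamma_\C(\frac12+s+k)$ with $k\in\Z+s_0+\frac12$.
Hence it is also independent of $\pi$ up to a rational function.
For a holomorphic discrete series representation of scalar type and the matching scalar section, $Z(s,\Phi)$ is Hua's integral $\int_G\Delta(g)^{s+k}dg$, which is a rational function.
It follows that $Z(-s,\Phi)/Z(s,\Phi)$ is always a rational function.
Thus $Z(s,\Phi)$ has finitely many poles and polynomial growth, which proves the claim.

Now integrate over $K$ and use exponential coordinates.
We obtain
\[
 Z(s)=\PI^{-aa'}\int_{\C^{aa'}}e^{-(s-s_0)\psi(X)}B(X)\,dX,
\]
where $\psi(X)=-\log\Delta(\exp X)=\|X\|^2+\cdots$, and both $\psi$ and $B$ have algebraic Taylor coefficients.
By Laplace's method, the expansion of $Z(s)$ at $s=+\infty$ has algebraic coefficients.
A rational function with this property belongs to $\Qbar(s)$.
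\end{proof}

\subsection{The inner product formula}

For $\phi_1,\phi_2\in\omega$, let $T(\phi_1,\phi_2)$ be the operator on $\AA(V)$ with kernel
\[
 \int_{[\U(W)]}\theta(\phi_1)(g,h)\overline{\theta(\phi_2)(g',h)}\,dh.
\]
Since $W$ is anisotropic, the Siegel--Weil formula holds for all $m,n$: up to a factor of $2$, this kernel is the value at $s_0$ of a Siegel Eisenstein series; see \cite{ya13}, \cite[\S7]{gqt}.
Write $\AA(V)[\pi]=\pi\otimes M$, where $M$ is the multiplicity space.
Unfolding shows that on this space
\begin{equation}
\label{eq:T}
 T(\phi_1,\phi_2)=T_\pi\otimes1.
\end{equation}
Up to the same factor, the matrix coefficients of $T_\pi$ on factorizable vectors are the values at $s_0$ of
\begin{equation}
\label{eq:rallis}
 \frac{L^S(s+\frac12,\pi\times\chi_W^{-1})}{\prod_{i=1}^nL^S(2s+i,\omega_{E/F}^{m-n+i})}\prod_{v\in S}Z_v(s),
\end{equation}
where the $Z_v(s)$ are local doubling zeta integrals.

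\begin{prop}
\label{p:rallis}
Assume that $m>n$, that $\pi_\infty$ is a discrete series representation, and that $L^S(s+\frac12,\pi\times\chi_W^{-1})$ and all local zeta integrals are holomorphic at $s_0$.
If $\phi_1,\phi_2$ are rational, then $T_\pi$ is
\[
 \PI^{-dmn/2}L^*(s_0+\tfrac12,\pi\times\chi_W^{-1})
\]
times a rational operator on $\pi$.
\end{prop}

\begin{proof}
The representation $\pi_f$ has a rational model, since it occurs in $H(V)$.
At a finite place, for rational data, $Z_v(s)$ is both a rational function of $q_v^{-s}$ and a Laurent series in $q_v^{-s}$ with algebraic coefficients.
So $Z_v(s_0)\in\Qbar$.
At a real place, we use Proposition \ref{p:zeta}.
By the Siegel--Klingen theorem, the denominator of \eqref{eq:rallis} at $s_0$ is $\sim\PI^{dn(m-n)+dn(n+1)/2}$.
Comparing exponents gives the assertion.
\end{proof}

\section{Nonvanishing of theta classes}

In this section, we assume that $m=n+1$ and construct the lifts used in the proof.

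\subsection{The real case}
\label{ss:real}

Let $\pi$ be a discrete series representation of $\U(a,a')$.
Assume that $c_W$ is not an entry of its signed sequence and that all entries below $c_W$ have sign $-$.
Form a new signed sequence as follows:
\begin{itemize}[leftmargin=*]
\item reverse the signs of the entries above $c_W$;
\item insert $c_W$, with a sign of our choice;
\item add $c_V-c_W$ to all entries.
\end{itemize}
Let $\tau$ be the resulting discrete series representation, of $\U(b,b')$ say.
Then $\tau$ is the theta lift of $\pi$; see \cite{li} and \cite[Theorem 4.1(i), \S8.1]{ich}.

\begin{lem}
\label{l:local}
There is a rational $R\in\RR_v$ such that $CR$ has type $\sigma_\pi\boxtimes\sigma_\tau$ and has nonzero image in $H^*(\p_V^-\oplus\p_W^-,\pi\boxtimes\tau)$.
If $\pi$ has no entries below $c_W$, then $R$ does not involve $t$.
\end{lem}

\begin{proof}
Subtract $c_W$ from the entries of $\pi$.
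Let $\alpha_1>\dots>\alpha_a>0$ be those with sign $+$, and let $\gamma_1>\dots>\gamma_g>0>\delta_1>\dots>\delta_e$ be those with sign $-$.
All of these are integers.
We have $b=g$ or $b=g+1$, and in the second case we put $\gamma_b=0$.
Define
\begin{gather*}
 \alpha_i^0=\alpha_i-(a+1-i),\qquad\gamma_l^0=\gamma_l-(b-l),\qquad\delta_j^0=\delta_j+j+g-b,\\
 A_i=\#\{l\mid\gamma_l<\alpha_i\},\qquad B_l=\#\{i\mid\alpha_i<\gamma_l\}.
\end{gather*}
Then $\alpha^0$ and $\gamma^0$ are partitions, and $\delta^0$ is nonincreasing and nonpositive.
Let $D(\alpha^0,\gamma^0,\delta^0)$ be the usual highest weight vector with these weights: a product of upper left minors of $x$ and $y$ and lower right minors of $t$.
It lies in $\RR_v$, because the rows and columns used by $t$ are disjoint from those used by $y$ and $x$.
Put
\[
 R=D(\alpha^0,\gamma^0,\delta^0),\qquad R_1=D(\alpha^0+A,\gamma^0+B,\delta^0).
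\]
Substitution in the formula for $\Lambda(\sigma)$ shows that $CR$ has type $\sigma_\pi\boxtimes\sigma_\tau$.
Substitution in the formula $\lambda+\rho_n-\rho_c$ shows that $R_1$ has the highest weight of the lowest $K$-type of $\pi\boxtimes\tau$.
For instance, apart from $c_W$, the $i$-th coordinates for $\sigma_\pi$ and for the lowest $K$-type of $\pi$ are
\[
 \alpha_i-\big(\tfrac{a+1}2-i\big)+\tfrac{a'}2=\alpha_i^0+b+\tfrac{b'-b}2,\qquad
 \alpha_i-\big(\tfrac{a+1}2-i\big)+\big(\tfrac{a'}2-b+A_i\big)=\alpha_i^0+A_i+\tfrac{b'-b}2.
\]
The lowest $K$-type of $\tau$ has minimal degree by \cite[Proposition 1.4]{paul} (see also \cite[\S7]{ich}).
So by \cite{howe}, the joint harmonic $R_1$ has nonzero image in $\pi\boxtimes\tau$.

Consider the coefficient in $C$ of the exterior monomial
\[
 \bigwedge_{\alpha_i<\gamma_l}\xi_{il}\wedge\bigwedge_{\alpha_i>\gamma_l}\zeta_{li},
\]
where $\xi_{il}$ means $\xi_{ij}$ with $j=l$ and $\zeta_{li}$ means $\zeta_{lk}$ with $k=i$.
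In any term that contributes, the set of pairs $(i,l)$ for which $\eta_{il}$ supplies a factor $\xi$ has row sums $b-A_i$ and column sums $B_l$.
The staircase $\{(i,l)\mid\alpha_i<\gamma_l\}$ is the only set with these sums.
Hence the coefficient is
\[
 \pm\prod_i\det(y_{jl})_{j,l\le b-A_i}\prod_l\det(x_{ik})_{i,k\le a-B_l}=\pm D(A,B,0).
\]
Thus $\pm R_1$ is a coefficient of $CR$, so the image of $CR$ is a nonzero cochain.
Its class is nonzero by Lemma \ref{l:coh}(i).
\end{proof}

\subsection{The global case}

For a theta class $\Theta$, let $\Theta_\pi$ be its component in $H(\pi)\otimes H(W)$.
A \emph{contraction} of $\Theta_\pi$ is its image in $H(\pi)$ under a rational functional on $H(W)$.
Note that $\Theta_\pi$ is rational if and only if all its contractions are rational.

\begin{lem}
\label{l:lift}
Let $\pi$ be an eligible representation of $\U(V)$ with base change $\Pi$.
At each real place, perform the construction of \S\ref{ss:real}, and assume that the resulting sequences are separated and that one of them has constant sign.
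Assume also that $\chi_W$ is ramified at an inert place $w\nmid2$ where $V,\pi,\Pi$ are unramified.
Then there is a space $W$ with the resulting signatures such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item
The theta lift $\tau$ of $\pi$ to $\U(W)$ is nonzero and eligible, with the resulting signed sequences and with base change $(\Pi\chi_W^{-1}\boxplus1)\chi_V$.
The assumptions of Proposition \ref{p:rallis} hold.
\item
The contractions of the classes $\Theta(R,\varphi)_\pi$ span $H(\pi)$, where $R$ runs over the $K_V\times K_W$-span of the product of the polynomials in Lemma \ref{l:local}.
\item
Given finitely many other inert places, prime to $2$, at which all the data are unramified, we may take $W$ and $\tau$ to be unramified there.
\end{enumerate}
\end{lem}

\begin{proof}
At every finite place, $\pi_v$ has a nonzero lift to some space of dimension $n+1$, by the conservation relation \cite{sz} or by \cite{mi}.
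At unramified places we may take the unramified space, and then the lift is unramified with the stated parameter.

At $w$, both spaces of dimension $n+1$ will do.
Otherwise the conservation relation gives a nonzero lift in dimension $n-1$.
The representation $\pi_w$ embeds in an unramified principal series, while $\chi_{W,w}$ is ramified.
So Kudla's filtration \cite{ku} would give a nonzero lift of the trivial representation of $\U(0)$ in dimension $-1$, or of $\U(1)$ in dimension $0$.
The first is absurd, and in the second case the Weil representation is a ramified character.
By choosing the space at $w$ to satisfy the product formula, we obtain a global space $W$ for which all local lifts are nonzero.

The value $L^S(1,\Pi\times\chi_W^{-1})$ is finite and nonzero by \cite{js}.
At every place, some local zeta integral is nonzero or has a pole at $s_0$; see \cite[Proposition 7.1]{ich} at real places, and \cite[\S11]{gqt}, \cite[Lemma 8.6]{ya14} at finite places.
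Since \eqref{eq:rallis} is finite at $s_0$ for all data, no local integral has a pole, and $T_\pi\ne0$ for some data.
Therefore every irreducible $\pi'\subset\AA(V)[\pi]$ has a nonzero theta lift, which is isomorphic to $\tau=\bigotimes_v\theta(\pi_v)$.
This proves (i) and (iii).

The span in (ii) is stable under $K\times\U(V)(\A_f)$.
If it were proper, it would be orthogonal to $H^*(\p^-,\pi')$ for some $\pi'$.
But the projection of the theta map to $\pi'\otimes\AA(W)$ has image $\pi'\boxtimes\tau$, so this contradicts Lemma \ref{l:local}.
\end{proof}

By Howe duality, in this situation we have $\Theta_\pi=\Theta_\tau\in H(\pi)\otimes H(\tau)$.

\begin{prop}
\label{p:edge}
In the situation of Lemma \ref{l:lift}, assume that the classes $\Theta_\pi$ are rational and that $\tau$ has a period.
Then $\pi$ has a period, and
\[
 Q(\pi)Q(\tau)\sim L^*(1,\Pi\times\chi_W^{-1})\,\Omega\Big(\sum_j\lambda_j-nc_W,2\Big)\,\Omega(c_W,4p_V)\,\Omega(c_V,4p_W).
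\]
\end{prop}

\begin{proof}
The central weight of the relevant cocycles is $\sum_j\lambda_j-nc_W$.
So the right-hand side is $B=\NN^2\PI^{-dmn/2}L^*(1,\Pi\times\chi_W^{-1})$.
Take a class as in Lemma \ref{l:lift}(ii) and write $\Theta_\pi=\sum_ie_i\otimes f_i$ with $e_i,f_i$ rational and the $e_i$ linearly independent.
By Lemma \ref{l:coh}(i), $\Theta_\pi$ is the orthogonal projection of the cochain $\NN\theta(CR\otimes\varphi)$.
Hence the operator
\[
 z\mapsto\sum_{i,j}\langle f_i,f_j\rangle\langle z,e_j\rangle e_i
\]
on $H(\pi)$ is $\NN^2$ times a sum of tensor products of rational operators on $\bigwedge\p^+$ with operators $T(\phi_1,\phi_2)$, for rational $\phi_1,\phi_2$.
We have $H(\pi)=\sigma_\pi\otimes\pi_f\otimes M$, and its rational structure is the tensor product of rational structures on the three factors.
So by \eqref{eq:T} and Proposition \ref{p:rallis}, the operator is $B$ times a rational operator.

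We may take the $f_i$ to be linearly independent too.
Then $(\langle f_i,f_j\rangle)$ is $Q(\tau)$ times an invertible matrix over $\Qbar$.
Hence $\langle z,e_j\rangle\in BQ(\tau)^{-1}\Qbar$ for every rational $z$.
As the theta class varies, the $e_j$ span $H(\pi)$ by Lemma \ref{l:lift}(ii).
\end{proof}

\section{Theta classes of characters}
\label{s:char}

In this section, we prove the rationality of certain theta classes integrated over $[\U(W)]$.

\subsection{Setup}

Let $V$ be a partner of $W$ with $n>m$, such that $a\ge b'$ and $a'\ge b$ at every real place.
Put $c=-c_V$ and assume that
\begin{equation}
\label{eq:c}
 c_v\ge\tfrac n2,\quad\text{with strict inequality if $V_v$ is indefinite.}
\end{equation}
At a real place, let $\PP(\alpha,\beta)\subset\C[x,y]$ be the space of polynomials on which $\GL(W^-)$ acts by $\det^\alpha$ and $\GL(W^+)$ acts by $\det^\beta$, for the natural action.
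If $\alpha,\beta\ge0$, then this is an irreducible representation of $K_V$, with highest weight $(\alpha^{b'},0,\dots,0;\beta^b,0,\dots,0)$.
Put
\[
 \alpha=c-b-\tfrac12(a-a'),\qquad\beta=c+b'-\tfrac n2,
\]
\[
 \sigma=\PP(\alpha,\beta),\qquad\sigma'=\PP(\alpha+b,\beta-b'),\qquad\mu=\PP(\alpha+b,\beta+a-b').
\]
We use the same letters for their tensor products over the real places, and we identify $\sigma,\sigma'$ with the $K_V$-types of $C\sigma,C\sigma'$.
The exponents are chosen so that $K_W$ acts on $C\sigma$ as on $\vol_W$, and acts trivially on $C\sigma'$.

\begin{prop}
\label{p:char}
For rational $R\in\sigma$ and $\varphi\in\omega_f$, the class $\tr_W\Theta(R,\varphi)\in H(V)$ is rational.
\end{prop}

This class has degree $i_0=\sum_vb(a-b')$.
We write $\theta(\phi,1)$ for the integral of $\theta(\phi)$ over $[\U(W)]$.

\begin{lem}
\label{l:unique}
There is only one irreducible unitary representation $X$ of $\U(V)(F\otimes\R)$ such that $\sigma$ occurs in $H^{i_0}(\p^-,X)$, and it occurs once.
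Moreover, $\Lambda(\sigma')$ is a permutation of $\Lambda(\sigma)$ at every place.
\end{lem}

\begin{proof}
We may work at a place where $V$ is indefinite.
After subtracting $c_W$, the signed sequence of $\sigma$ consists of
\begin{itemize}[leftmargin=*]
\item a string of length $m$ centered at $c$, with $b$ signs $-$ followed by $b'$ signs $+$;
\item a string of length $n-m$ centered at $0$, with $a'-b$ signs $-$ followed by $a-b'$ signs $+$.
\end{itemize}
The gap between them is $c-\frac n2+1\ge2$.
By Lemma \ref{l:coh}(ii), the partition into these two strings gives degree $b(a-b')$.
Cutting a string that contains both signs increases the degree, and cutting a string of constant sign does not change the representation.
So this is the smallest possible degree and it is attained by one representation only.
The K\"unneth formula now gives the first assertion.
For $\sigma'$, the entries are the same, but the first string has its $b'$ signs $+$ first.
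\end{proof}

\subsection{The case $m=1$}

By \ref{T2} and Fourier expansion on $[\U(W)]$, Proposition \ref{p:char} for $m=1$ and all $\chi_V$ is equivalent to the following statement:
\begin{equation}
\label{eq:unary}
 \text{$\Theta(R,\varphi)$ is rational if $R$ involves only $x,y$ and the central weight of $CR$ satisfies \eqref{eq:c}.}
\end{equation}

\begin{lem}
\label{l:span}
If $m=1$, then the complex span $H_\theta$ of the classes in Proposition \ref{p:char} is a rational subspace of $H(V)$.
It is either zero or irreducible under $K\times\U(V)(\A_f)$.
\end{lem}

\begin{proof}
Assume that $H_\theta\ne0$.
The theta lift $\pi$ of the trivial character is irreducible \cite[Corollary 7.1.3]{kr}, and $\pi_\infty=X$ by Lemma \ref{l:unique}.
We use an argument of Rallis.
By Howe duality, the restriction of $T(\phi,\phi)$ to $\AA(V)[\pi]$ is the operator $f\mapsto\langle f,\theta(\phi,1)\rangle\theta(\phi,1)$.
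Since this has rank one for some $\phi$, \eqref{eq:T} shows that $\pi$ has multiplicity one.
By Lemma \ref{l:unique}, $H_\theta$ is thus the whole $\sigma\boxtimes\pi_f$-isotypic part of $H^{i_0}(V)$.
\end{proof}

Put $\epsilon=2p_W-1$.
The central weight of $CR$ is $c$.

\emph{Step 1.}
Suppose that at one place $W$ is positive and $V$ has signature $(a,1)$ with $a\ge1$, and that at all other places $V$ is definite of sign $-\epsilon$.
Then $C=\pm\vol\cdot y^a$.
Put $f=\PI^{dn/4}\theta(y^aR\otimes\varphi,1)$, so that
\[
 \tr_W\Theta(R,\varphi)=\pm\Omega(c,-\epsilon)\,\Omega(c_W,2p_V)\,[\vol\otimes f].
\]
The function $f$ is killed by $\p^+$, so $\bar f\in H^0(V)$.
Let $\epsilon_i\in\{\pm1\}^\Sigma$ be the sign of the $i$-th basis vector of $V$.
If $y^aR$ is a monomial whose $i$-th factor has central weight $\kappa_i$, then $\bar f$ has weight $(-\kappa_i-c_W)_i$.
By Lemma \ref{l:lines}, its values at finite adelic points lie in $\prod_i\Omega(\kappa_i,-\epsilon_i\epsilon)\Qbar$.
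We have $1+\epsilon_i-\epsilon_i\epsilon=2-\epsilon$ for all $i$, and $\sum_i\kappa_i=c$.
So \ref{R2} and \ref{R3} show that
\[
 f^*=\Omega(c,2-\epsilon)^{-1}\Omega(c_W,2p_V)^{-1}\bar f
\]
is rational.
Now apply Proposition \ref{p:rallis} with $V$ and $W$ switched; the local integrals converge absolutely in this case.
Together with \eqref{eq:damerell}, it gives
\[
 \langle f_1,f_2\rangle\in L^*(\tfrac n2,\chi_V^{-1})\Qbar=\Omega(c,2)\Qbar
\]
for any two such functions.
Hence the Serre pairing of $\tr_W\Theta(R,\varphi)$ with every $f_2^*$ is algebraic.
The $f_2^*$ separate the points of the rational subspace $H_\theta$, so the class is rational.

\emph{Step 2.}
In general, let $V_1$ be a space which is definite of sign $-\epsilon$ at every real place.
The hypothesis of \eqref{eq:unary} is unchanged if we replace $V$ by $V\oplus V_1$ and keep $R$.
The resulting class restricts to $\pm\Theta(R,\varphi)\cup\Theta(1,\varphi_1)$.
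The second factor is rational by Lemma \ref{l:holom}, and for suitable $\varphi_1$ it is nonzero at any given point.
So it suffices to prove \eqref{eq:unary} for $V\oplus V_1$.

Let $S$ be the set of real places where $ab>0$.
Taking $V_1$ large and using the Hasse principle and \ref{T3}, we may therefore assume that
\[
 V=V_0\oplus\bigoplus_{v\in S}V^{(v)},
\]
where $V^{(v)}$ has signature $(a_v,1)$ at $v$ and is definite of sign $-\epsilon$ elsewhere.
Then $p_{V_0}p_W=0$.
Choose a monomial $R\in\sigma$ whose factor at each $v\in S$ is a power of the variable $y$ belonging to $V^{(v)}$.
By \ref{T1}, Step 1, and Lemma \ref{l:holom}, the restriction of $\tr_W\Theta(R,\varphi)$ to $\U(V_0)\times\prod_v\U(V^{(v)})$ is rational for all rational $\varphi$.

We may assume that $H_\theta\ne0$.
Then this restriction is nonzero for some $\varphi$.
Indeed, it is represented by $\NN\bigwedge_v\vol_{V^{(v)}}\otimes\theta(\phi\otimes\varphi,1)$, where $\phi\in\mu$ is a monomial.
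The function here is holomorphic on $\U(V_0)$ and antiholomorphic on each $\U(V^{(v)})$, so the form is harmonic.
Since $\mu$ is irreducible, $\theta(\phi\otimes\varphi,1)\ne0$ for some $\varphi$.
By real approximation, we can translate $\varphi$ so that this function is nonzero at the identity.

By Lemma \ref{l:span}, the classes with this fixed $R$ span a rational subspace which is irreducible under $\U(V)(\A_f)$.
The restrictions of all translates thus define an injective rational map on it.
Hence these classes are rational, and the action of $K(\Qbar)$ gives the same for all rational $R\in\sigma$.
This proves \eqref{eq:unary}.

\subsection{The general case}

At a real place, put $\eta^0_{il}=\sum_j\xi_{ij}y_{jl}$.
The components of $C$ of degree zero and of top degree in $W$ are $C^0$ and $\pm C^1\wedge\vol_W$, where
\[
 C^0=\bigwedge_{i,l}\eta^0_{il},\qquad
 C^1=\bigwedge_l\sum_I\sgn(I,I^c)\det(x_I)\bigwedge_{i\notin I}\eta^0_{il}.
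\]
Here $I$ runs over the subsets of $\{1,\dots,a\}$ with $b'$ elements, and $x_I$ is the corresponding square submatrix.
For $R\in\sigma$ and $R'\in\sigma'$, both $C^1R$ and $C^0R'$ have coefficients in $\mu$.
Fix a rational $\varphi$ and put
\[
 z(R)=\NN[\theta(C^1R\otimes\varphi,1)]=\pm\tr_W\Theta(R,\varphi),\qquad z'(R')=\NN[\theta(C^0R'\otimes\varphi,1)].
\]

We first show that $z'$ is rational.
The K\"unneth component of $\Theta(R',\varphi)$ of degree zero in $W$ is a holomorphic function of weight zero on a compact Shimura variety, with values in $H(V)$.
So it is locally constant, and its average $z'(R')$ is a $\Q$-linear combination of its values at points of $\U(W)(\A_f)$.
Translating $\varphi$, it suffices to consider the value at the identity.
Restrict to the diagonal torus of $\U(W)$.
By \ref{T1}, we obtain a sum of products of theta classes for $V$ and lines in $W$, each of central weight $c$.
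These are rational by \eqref{eq:unary}.
As the total weight on each factor of the torus is zero, the value at the identity is rational by \ref{R2}.

Next we relate $z$ to $z'$.
At each real place, consider the operator
\[
 \mathcal D=\bigwedge_{l,k}\sum_i\eta^0_{il}\,\partial_{x_{ik}}.
\]
It commutes with $K_V$ and transforms under $K_W$ by $\det(W^+)^{b'}\det(W^-)^{-b}$.
So it maps $\sigma'$ to $\bigwedge^{bb'}\p_V^+\otimes\sigma$.
Expanding in minors, we find
\begin{equation}
\label{eq:capelli}
 (\mathcal DR')\wedge C^1=\pm C^0\sum_{I_1,\dots,I_b}\Big(\prod_l\det x_{I_l}\Big)\Big(\prod_l\det(\partial_x)_{I_l}\Big)R'.
\end{equation}
The operator in the sum acts on the irreducible module $\sigma'$ by an algebraic scalar.
It is a sum of operators $MM^*$ for the Fock inner product, where $M$ is multiplication by a polynomial.
The highest weight vector of $\sigma'$ is divisible by one of these polynomials, so the scalar is nonzero.

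Take the product of the operators $\mathcal D$ over all places and write $\mathcal DR'=\sum_\nu\xi_\nu\otimes S_\nu$.
Define
\[
 \Phi:\Hom_K(\sigma,H^{i_0}(V))\to\Hom_K(\sigma',H(V)),\qquad\Phi(w)(R')=\sum_\nu\xi_\nu\cup w(S_\nu).
\]
This map is rational by \ref{R1} and \ref{R4}, and $\Phi(z)$ is a nonzero algebraic multiple of $z'$ by \eqref{eq:capelli}.
By Lemma \ref{l:unique}, the source of $\Phi$ is the tensor product of a line with $\Hom(X,\AA(V))$, and $\Phi$ is induced by a map on this line.
So $\Phi$ is either zero or injective.

We may assume that $z\ne0$.
Then the $X$-isotypic component of $\phi\mapsto\theta(\phi\otimes\varphi,1)$ is nonzero on $\mu$, hence injective on $\mu$.
So the cochain defining $z'(R')$ has a nonzero $X$-isotypic component for $R'\ne0$.
By Lemmas \ref{l:unique} and \ref{l:coh}(i), we have $z'\ne0$.
Thus $\Phi$ is injective and $z$ is rational.
This proves Proposition \ref{p:char}.

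\section{Propagation of rationality}

In this section, we show that the rationality of $\Theta_\tau$ for one suitable partner implies it for all partners.

\subsection{A cup product}

Let $V$ and $Y$ be partners of $W$, with the same character $\chi_W$.
Assume that $\dim Y=m+1$, and that at each real place either $Y$ has signature $(b',b+1)$, or $V,Y$ are positive definite and $W$ is negative definite.
We mark the variables and indices belonging to $Y$ with a tilde.

\begin{lem}
\label{l:cup}
Let $\Theta(R,\varphi)$ and $\Theta(\tilde R,\tilde\varphi)$ be theta classes for $(V,W)$ and $(Y,W)$, where $\tilde R$ does not involve $\tilde t$.
If $-c_Y$ is sufficiently large in terms of $V$, $W$, $c_V$, and $\deg R$, then
\[
 \tr_W\big(\Theta(R,\varphi)\cup\Theta(\tilde R,\tilde\varphi)\big)\in H(V)\otimes H(Y)
\]
is rational.
\end{lem}

\begin{proof}
The pair $(V\oplus Y,W)$ satisfies the assumptions of \S\ref{s:char}.
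Let $\alpha,\beta,\sigma$ refer to this pair.
We may assume that $\alpha\ge\deg R$ at every place.
The trace depends only on the component $R_1$ of $R\tilde R$ on which $\GL(W^-)\times\GL(W^+)$ acts by $\det^\alpha\boxtimes\det^\beta$ at every place.
This component is still killed by the operators \eqref{eq:harmonic} for $(V,W)$, since their span is stable under $K_W$.

We work at one real place at a time.
If there are no variables $t$, then $R_1\in\sigma$.
Otherwise $\tilde x$ is a square matrix.
Put $X_{\tilde\imath j}=\sum_k\tilde x_{\tilde\imath k}t_{jk}$.
These polynomials are invariant under $K_W$, and they are algebraically independent over $\C(x,\tilde x,y,\tilde y)$.
Solving for $t$, we can write
\[
 R_1=\sum_\nu F_\nu(X)S_\nu,
\]
where the $F_\nu$ are distinct monomials and $S_\nu\in\C[x,\tilde x,(\det\tilde x)^{-1},y,\tilde y]$.
Each $S_\nu$ transforms like $R_1$, so it is $(\det\tilde x)^\alpha$ times a polynomial in $x\tilde x^{-1},y,\tilde y$ of degree at most $\deg R$ in $x\tilde x^{-1}$.
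Hence $S_\nu$ is a polynomial, and $S_\nu\in\sigma$.

Let $\mathfrak r\subset\p^+_{V\oplus Y}$ be the span of the $E_{\tilde\imath j}$.
Define an injective map
\[
 \iota:\Sym(\mathfrak r)\otimes\sigma\to\C[x,\tilde x,y,\tilde y,t],\qquad F\otimes S\mapsto F(X)S,
\]
and let $e=\iota^{-1}(R_1)$.
In the generalized Verma module of $\sigma$, the commutation relations give
\[
 E_{ji}(F\otimes S)=-\sum_{\tilde\imath}\frac{\partial F}{\partial X_{\tilde\imath j}}\otimes E_{\tilde\imath i}S,\qquad
 E_{\tilde\jmath\tilde\imath}(F\otimes S)=\sum_j\frac{\partial F}{\partial X_{\tilde\imath j}}\otimes E_{\tilde\jmath j}S,
\]
where $E_{\tilde\imath i}=\sum_k\tilde x_{\tilde\imath k}\partial_{x_{ik}}$ and $E_{\tilde\jmath j}=\sum_l\tilde y_{\tilde\jmath l}\partial_{y_{jl}}$ on $\sigma$.
Therefore
\[
 \iota(E_{ji}e)=-\sum_k\partial_{x_{ik}}\partial_{t_{jk}}R_1=0,\qquad
 \sum_{\tilde\imath}\tilde x_{\tilde\imath k}\,\iota(E_{\tilde\jmath\tilde\imath}e)=\sum_l\tilde y_{\tilde\jmath l}\sum_j\partial_{y_{jl}}\partial_{t_{jk}}R_1=0.
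\]
As $\tilde x$ is generically invertible, $e$ is killed by $\p_V^-\oplus\p_Y^-$.

Now apply \ref{R6} to $e$, over all places, and to the classes $\tr_W\Theta(S,\varphi\otimes\tilde\varphi)$ with $S\in\sigma$, which are rational by Proposition \ref{p:char}.
On polynomials that do not involve $u$ or $\tilde u$, the operator $E_{\tilde\imath j}$ is multiplication by $X_{\tilde\imath j}$, and it preserves the central weight.
So by \ref{T1}, the resulting rational class is the class in the statement, up to sign.
\end{proof}

\subsection{A key proposition}

We call an eligible representation $\tau$ \emph{arithmetic} if the conclusion of Theorem \ref{t:theta} holds for it.

\begin{prop}
\label{p:key}
Let $\tau$ be an eligible representation of $\U(W)$.
Suppose that Lemma \ref{l:lift} provides a lift of $\tau$ to a partner $V_1$ of dimension $m+1$, and that the classes $\Theta_\tau$ for this pair are rational.
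Then $\tau$ is arithmetic.
\end{prop}

\begin{proof}
Let $\Theta(R,\varphi)$ be a theta class for an arbitrary partner $V$.
By \ref{T2}, we may assume that $\chi_W$ is the same for $V$ and $V_1$.
Apply Lemma \ref{l:lift} to $\bar\tau$ with a character $\chi_Y$ of very negative weight, ramified at a suitable inert place.
Give the inserted entry the sign $-$, except at $v_0$ when $W$ is negative there, where we give it the sign $+$.
We obtain a partner $Y$ with the signatures required in Lemma \ref{l:cup}.
We also obtain theta classes $\tilde\Theta$ for $(Y,W)$, with polynomials not involving $\tilde t$, such that the contractions of the $\tilde\Theta_{\bar\tau}$ span $H(\bar\tau)$.

We take $-c_Y$ so large that Lemma \ref{l:cup} applies both to $R$ and to the finite-dimensional space of polynomials for $V_1$ in Lemma \ref{l:lift}(ii).
The $\tau$-component of a theta class is again a theta class: project the polynomial to a $K_W$-type and apply a rational Hecke operator to the finite component.
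So by Lemma \ref{l:cup}, every contraction of $\tilde\Theta_{\bar\tau}$ has algebraic Serre pairing with the contractions in $H(\tau)$ coming from these polynomials for $V_1$, and with those of $\Theta(R,\varphi)_\tau$.

The contractions coming from $V_1$ are rational and span $H(\tau)$.
Hence the contractions of the $\tilde\Theta_{\bar\tau}$ are rational.
These span $H(\bar\tau)$, so the contractions of $\Theta(R,\varphi)_\tau$ are rational too.
\end{proof}

\section{Proof of Theorems \ref{t:period} and \ref{t:theta}}

In this section, we construct a chain of theta lifts and argue by descending induction along it.

\subsection{A chain of lifts}

Let $\pi_0$ be a representation of type $(\Pi,\lambda,J)$ of $\U(V_0)$, where $V_0$ is definite at $v_0$.
Fix an auxiliary system.
List the pairs $(v,i)\in\II$ with $v\ne v_0$ and $e_{v,i}\ne0$ in order, and let $\chi_1,\dots,\chi_N$ be the corresponding characters, of weights $c_1,\dots,c_N$.
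Each place $v$ contributes an even number of pairs, and their values $e_{v,i}$ are $+1,-1,\dots,+1,-1$.
Thus $N$ is even, and the $k$-th pair has $e_{v,i}=(-1)^{k-1}$.

Choose the additive character, the element of trace zero, and a character $\nu$ of odd parity to be unramified at all the places $w_{v,i}$.
Put $\nu_k=1$ for even $k$ and $\nu_k=\nu$ for odd $k$, and let $h_k$ be the weight of $\nu_k$.
We define $\pi_k$ on $\U(V_k)$ inductively, by applying Lemma \ref{l:lift} to $\pi_{k-1}$ with
\[
 \chi_W=\chi_k\nu_{k-1},\qquad\chi_V=\chi_k\nu_k.
\]
At every real place, we give the inserted entry the sign that its neighbors have after the reversal.
We keep $V_k$ and $\pi_k$ unramified at the places $w_{v,i}$ not yet used.
Then $\pi_k$ has base change $(\Pi\boxplus\chi_1\boxplus\dots\boxplus\chi_k)\nu_k$, and its entries are those of $\lambda$ together with $c_1,\dots,c_k$, all shifted by $h_k$.

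Let us check that this is possible.
Consider the step belonging to $(v,i)$.
At a place $w\ne v$, the new entry lies below all the others.
So all signs are reversed, and the lowest run of equal signs is lengthened by one.
After all the steps belonging to $v$, which are even in number, the earlier signs at $w$ are restored.

At $v$ itself, if $0<i<n$, then all signs below the new entry are $-$ and the sign directly above it is $+$.
So the step removes the lowest change of sign.
If $i=n$, then the lowest sign is $+$, and the step turns it into $-$.
If $i=0$, then all signs are already $-$, and they remain so.
In every case no new change of sign is created, so the sequences stay separated.
After the steps belonging to $v$, all signs at $v$ are $-$.

At $v_0$, each $V_k$ is definite and the sign alternates, so $V_{k-1}$ and $V_k$ are partners of each other.
The space $V_N$ is negative definite at every $v\ne v_0$, and at $v_0$ it has the same sign as $V_0$.

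\subsection{Rationality}

If $V$ is a partner of $V_N$, then $p_Vp_{V_N}=0$.
So $\pi_N$ is arithmetic by Lemma \ref{l:holom}.
Suppose that $\pi_k$ is arithmetic.
Then for the pair $(V_{k-1},V_k)$, the classes $\Theta_{\pi_{k-1}}=\Theta_{\pi_k}$ are rational.
By Proposition \ref{p:key}, $\pi_{k-1}$ is arithmetic.
Hence all the $\pi_k$ are arithmetic.
Since $\pi_0$ is arbitrary, this proves Theorem \ref{t:theta}.

\subsection{Periods}

Now assume that $V_0$ is negative definite at $v_0$.
Then $e_{v_0,i}=0$ for all $i$, and $V_N$ is totally negative definite.
By \ref{R1} and \ref{R2}, rational classes in $H(V_N)=\AA(V_N)$ take algebraic values on $K(\Qbar)\times\U(V_N)(\A_f)$.
By the Schur orthogonality relations, their Petersson products are finite sums of algebraic numbers.
So $Q(\pi_N)\sim1$.

By Proposition \ref{p:edge}, each $\pi_k$ has a period.
Put $p_k=p_{V_k}$.
Using \eqref{eq:damerell} for the factors $L^*(1,\chi_j\chi_k^{-1})$, we obtain
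\begin{align*}
 Q(\pi_{k-1})Q(\pi_k)\sim{}&L^*(1,\Pi\times\chi_k^{-1})\,\Omega\Big(\sum_j\lambda_j-nc_k,2\Big)\prod_{j<k}\Omega(c_j-c_k,4\cdot\1_{c_j>c_k})\\
 &\times\Omega(c_k+h_{k-1},4p_{k-1})\,\Omega(c_k+h_k,4p_k).
\end{align*}
For $j\le k$, let $s_{k,j}\in\{0,1\}^\Sigma$ indicate the places at which the entry $c_j+h_k$ of $\pi_k$ has sign $+$.
In the $k$-th step, an entry above the inserted one has sign $+$ in exactly one of $\pi_{k-1},\pi_k$, and an entry below it has sign $-$ in both.
Therefore
\[
 s_{k-1,j}+s_{k,j}=\1_{c_j>c_k}\quad(j<k),\qquad p_{k-1}+p_k=I_k+\sum_{j<k}\1_{c_j>c_k}+s_{k,k},
\]
where $I_k$ counts the entries of $\lambda$ above $c_k$ at each place.
Hence the numbers
\[
 \widetilde Q_k=Q(\pi_k)\,\Omega(h_k,4p_k)^{-1}\prod_{j\le k}\Omega(c_j,4s_{k,j})^{-1}
\]
satisfy
\[
 \widetilde Q_{k-1}\widetilde Q_k\sim P(\chi_k),\qquad\widetilde Q_0=Q(\pi_0),\qquad\widetilde Q_N\sim1.
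\]
It follows that
\[
 Q(\pi_0)\sim\prod_{k=1}^NP(\chi_k)^{(-1)^{k-1}}=\prod_{(v,i)\in\II}P(\chi_{v,i})^{e_{v,i}}.
\]
This proves Theorem \ref{t:period}.

\end{document}
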